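\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\pp}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ccon}{C^{con}_0}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{The threshold for regularity in the Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ be a convex solution of $\det D^2u=f$ that vanishes on the boundary of a bounded convex domain in $\R^n$. If $f$ is integrable, then Alexandrov's estimate makes $u$ H\"older continuous. If $f$ is bounded away from $0$ and $\infty$, then theorems of Caffarelli and of De Philippis and Figalli make $u$ strictly convex, $C^1$ and locally $W^{2,1}$. We find the exact point between these hypotheses at which regularity begins. Suppose that for each $\tau\in(0,1]$ the bounds $\lambda(\tau)\le f\le\Lambda(\tau)$ hold up to an error $\tau$ in $L^1$. We prove all three conclusions, with explicit moduli, when
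\[
\int_0^1\sqrt{\frac{\lambda(\tau)}{\Lambda(\tau)}}\ \frac{d\tau}{\tau}=\infty .
\]
No pointwise bound or doubling condition is assumed. The criterion is also necessary: for $W^{2,1}$ regularity in every dimension $n\ge2$, and for strict convexity and for differentiability when $n\ge3$. For example, it is enough that $\exp(f+1/f)$ be integrable, but no $L^p$ bound on $f$ and $1/f$ with $p<\infty$ is enough.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be bounded, open and convex, and let $\Ccon(\bar\Omega)$ denote the set of continuous convex functions on $\bar\Omega$ that are zero on $\pp\Omega$. If $u\in\Ccon(\bar\Omega)$ solves $\det D^2u=f$ in the sense of Alexandrov, then Alexandrov's estimate gives
\begin{equation}\label{alex}
|u(x)-u(y)|\le C_n\diam(\Omega)^{\frac{n-1}n}\,|x-y|^{1/n}\Big(\int_\Omega f\Big)^{1/n}.
\end{equation}
Griffin, Idu and Jerrard \cite{GIJ} determined the best modulus of continuity in \eqref{alex} in terms of the geometry of $\pp\Omega$. Their work describes the continuity that follows from a bound on $\int f$ alone.

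Much more is true if $0<\lambda\le f\le\Lambda$. Then $u$ is strictly convex and locally $C^{1,\alpha}$, by Caffarelli \cite{Caf90,Caf91}. It lies in $W^{2,1}_{loc}$, by De Philippis and Figalli \cite{DF}, and in fact in $W^{2,1+\ep}_{loc}$ \cite{DFS,Schmidt}. These results underlie many applications of the equation, for instance to optimal transport and to semigeostrophic flow \cite{ACDF}. The two-sided bound cannot simply be discarded, as the examples in \cite{Wang,Mooney16,DT} show.

This paper determines how large, and how small, $f$ may be before these theorems fail. We first fix a way to record the size of $f$. By a \emph{pair of bounds} we mean functions $\lambda,\Lambda$ on $(0,1]$ such that $0<\lambda\le1\le\Lambda<\infty$, with $\lambda$ nondecreasing and $\Lambda$ nonincreasing. We write $\calS(\Omega,\lambda,\Lambda)$ for the set of $u\in\Ccon(\bar\Omega)$ that solve $\det D^2u=f$ for some $f$ satisfying
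\begin{equation}\label{H}
\int_\Omega\Big(1-\frac f{\lambda(\tau)}\Big)_+\le\tau,\qquad
\int_\Omega\Big(\frac f{\Lambda(\tau)}-1\Big)_+\le\tau\qquad\mbox{for all }\tau\in(0,1].
\end{equation}
Every integrable $f$ that is positive a.e. satisfies \eqref{H} for some pair of bounds. We set
\[
\kappa(\tau):=\sqrt{\frac{\Lambda(\tau)}{\lambda(\tau)}},\qquad
J(r):=\int_r^1\frac{d\tau}{\tau\kappa(\tau)},\qquad \omega(r):=e^{-J(r)},
\]
with $\omega(r)=1$ for $r\ge1$. The condition that separates regularity from its failure is
\begin{equation}\label{div}
\int_0^1\frac{d\tau}{\tau\kappa(\tau)}=\infty ,
\end{equation}
or equivalently $\omega(0)=0$. In the next two theorems $\Omega'$ is any set compactly contained in $\Omega$, the exponent $c>0$ depends only on $n$, and $C$ depends only on $\Omega,\Omega',\lambda,\Lambda$.

The first result concerns the gradient.

\begin{theorem}\label{T1}
If \eqref{div} holds, then every $u\in\calS(\Omega,\lambda,\Lambda)$ is strictly convex and continuously differentiable in $\Omega$. Moreover, for $x,y\in\Omega'$,
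\begin{align}
|\nabla u(x)-\nabla u(y)|&\le C\,\omega(|x-y|)^c,\label{mod1}\\
|x-y|&\le C\,\omega\big(u(y)-u(x)-\nabla u(x)\cdot(y-x)\big)^c.\label{mod2}
\end{align}
\end{theorem}

The second, which is the main result, concerns the Hessian.

\begin{theorem}\label{T2}
If \eqref{div} holds, then every $u\in\calS(\Omega,\lambda,\Lambda)$ belongs to $W^{2,1}_{loc}(\Omega)$, and
\begin{equation}\label{tail}
\int_{\Omega'\cap\{|D^2u|>T\}}|D^2u|\,dx\le C\,\omega(1/T)^c\qquad\mbox{for all }T>0 .
\end{equation}
\end{theorem}

\begin{remark}
For constant $\lambda$ and $\Lambda$ we have $\omega(r)=r^{1/\kappa}$, and the theorems reduce to the $C^{1,\alpha}$ and $W^{2,1+\ep}$ estimates. The boundary condition serves only to give strict convexity. Both theorems apply locally to any strictly convex solution, since one can subtract an affine function and restrict to a small sublevel set.
\end{remark}

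Condition \eqref{div} does not change if $\lambda$ or $\Lambda$ is multiplied by a constant. With this understood, it cannot be weakened at all.

\begin{theorem}\label{T3}
Let $\lambda,\Lambda$ be any pair of bounds for which \eqref{div} fails. For each of the following statements there are a constant $C$, a domain $\Omega$ and a function $u\in\calS(\Omega,\lambda/C,C\Lambda)$ for which it holds.
\begin{enumerate}
\item[(a)] $(n\ge2)$ The distributional Hessian of $u$ has a nonzero singular part, although $u$ is strictly convex and $C^1$.
\item[(b)] $(n\ge3)$ The function $u$ is constant on a segment in $\Omega$.
\item[(c)] $(n\ge3)$ The function $u$ fails to be differentiable at a point of $\Omega$.
\end{enumerate}
\end{theorem}

Thus for $n\ge3$, three different regularity properties have one and the same threshold. On the scale of exponential classes it takes the following form.

\begin{corollary}\label{cor:exp}
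Let $a,b\in(0,\infty]$, and consider solutions $u\in\Ccon(\bar\Omega)$ for which $\exp(f^a)$ and $\exp(f^{-b})$ are integrable. (For $a=\infty$ or $b=\infty$ this means that $f$ or $1/f$ is bounded.) All such solutions, on all domains, lie in $W^{2,1}_{loc}$ if and only if
\[
\frac1a+\frac1b\le2 .
\]
For $n\ge3$ the same is true with strict convexity, or with differentiability, in place of $W^{2,1}_{loc}$.
\end{corollary}

Indeed, such an $f$ satisfies \eqref{H} with $\Lambda=C\log^{1/a}(e/\tau)$ and $1/\lambda=C\log^{1/b}(e/\tau)$, and then \eqref{div} says that $\frac1a+\frac1b\le2$. If $\frac1a+\frac1b>2$, apply Theorem \ref{T3} with the finite exponents among $a,b$ slightly increased.

\begin{corollary}\label{cor:entire}
Let $u:\R^n\to\R$ be a convex solution of $\det D^2u=f$. Suppose that on each ball, \eqref{H} holds for some pair of bounds satisfying \eqref{div}. Then $u$ is strictly convex, $C^1$ and locally $W^{2,1}$.
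\end{corollary}

\begin{remark}
Corollary \ref{cor:entire} covers the optimal transport of a periodic density to the uniform one. It also covers the Minkowski problem, when applied to the restrictions of the support function to the tangent planes of the sphere. Thus a convex body is strictly convex and has $C^1$ boundary whenever its surface area measure has a density satisfying \eqref{H} and \eqref{div}.
\end{remark}

\begin{remark}
We make no attempt to find the best exponent $c$, and we do not claim that Theorem \ref{T1} is sharp when $n=2$. For bounded densities, Mooney \cite{Mooney15} proved $W^{2,1}$ regularity even for solutions that are not strictly convex. We do not know whether that remains true under \eqref{div}.
\end{remark}

We end the introduction with some comments on earlier work and on the proofs. The known extensions of the regularity theory beyond bounded densities mostly rest on structural assumptions. Caffarelli \cite{Caf91} allows measures that are doubling on convex sets, and \cite{DFS} allows weights built from powers of polynomials. A density satisfying \eqref{H} and \eqref{div} need not be doubling. For bounded densities in the plane, Lu, Yan, Yu and Zhou \cite{LYYZ} recently found the optimal Sobolev exponent, by way of mixed gradient coordinates. The nearest analog of our theorems that we know is in the theory of the degenerate Beltrami equation, where David's theorem \cite{David} and divergence conditions of Lehto type \cite[Chapter 20]{AIM} play a similar role.

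Theorem \ref{T1} follows the scheme of Caffarelli's localization argument. The square root in $\kappa$ comes from replacing the exponent $1/n$ in \eqref{alex} by the exponent $2/n$ of the barrier in \cite{Caf90}. For Theorem \ref{T2} we avoid the coverings by sections used in \cite{DF,DFS,Schmidt}, whose constants depend on doubling. We take a partial Legendre transform and solve a Monge-Amp\`ere obstacle problem on each slice. The energy lost in passing from the obstacle to the solution turns out to be a \emph{convex} function of the obstacle. This gives a decomposition of Calder\'on-Zygmund type that needs no hypothesis on the size of $f$ (Proposition \ref{prop:CZ}). The first variation of the energy of an envelope is computed in the spirit of Berman and Boucksom \cite{BB}, and the integrand in \eqref{Hdef} was suggested by the quasiconvex functions of \v Sver\'ak \cite{Sverak}. The examples use staircase laminates, as in \cite{Faraco,DT}, and a modification of Pogorelov's singular solution \cite{Pogorelov}.

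\section{Preliminaries, and the proof of Theorem \ref{T1}}

For a convex function $u$ we write $\mu_u(E):=|\pp u(E)|$, where $\pp u$ is the subgradient. The equation $\det D^2u=f$ means that $\mu_u=f\,dx$. We will use the following facts, for which see \cite{Gutierrez,Figalli}.
\begin{itemize}
\item The measure $\mu_u$ is weakly continuous under locally uniform convergence. Its absolutely continuous part has density $\det D^2u$, the determinant of the pointwise Hessian.
\item The vectors that are subgradients at two distinct points form a null set.
\item The comparison principle holds. For a finite measure, the Dirichlet problem is uniquely solvable with zero data on any bounded convex domain, and with continuous data on a ball.
\end{itemize}
After an affine normalization by John's lemma, \eqref{alex} gives
\begin{equation}\label{alexvol}
\max|v|^n\le C_n|S|\,\mu_v(S)\qquad\mbox{for }v\in\Ccon(\bar S).
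\end{equation}

Condition \eqref{H} is equivalent to
\begin{equation}\label{Hset}
\lambda(\tau)(|E|-\tau)\le\mu_u(E)\le\Lambda(\tau)(|E|+\tau)
\end{equation}
for all Borel sets $E$ and all $\tau\in(0,1]$. In particular $f>0$ a.e. Since $\kappa\ge1$ and $\kappa$ is nonincreasing, $k\mapsto J(e^{-k})$ is concave and $1$-Lipschitz on $[0,\infty)$. Therefore, for $r\le1\le A$ and $0<\theta\le1$,
\begin{equation}\label{omega}
r\le\omega(r),\qquad\omega(Ar)\le A\,\omega(r),\qquad\omega(r^\theta)\le\omega(r)^\theta .
\end{equation}

We start with an improvement of Alexandrov's estimate. It says that a point where $v$ is comparable to its minimum stays away from the boundary. We write $W_e(S)$ for the width of $S$ in the direction of a unit vector $e$.

\begin{lemma}\label{lem:key}
There is a constant $c_n>0$ with the following property. Let $v\in\Ccon(\bar S)$, and suppose that
\[
l(|E|-\ep)\le\mu_v(E)\le L(|E|+\ep)\qquad\mbox{for all Borel }E\subset S,
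\]
where $0<l\le L\le\kappa^2l$ and $0<\ep\le c_n|S|/\kappa$. If $v(a)\le\frac14\min v$, then for every unit vector $e$,
\[
\sup_{x\in S}\,e\cdot(x-a)\ge\frac{c_n}\kappa\,W_e(S).
\]
\end{lemma}

\begin{proof}
Let $h=\max|v|$. Constants in this proof depend only on $n$.

\emph{Step 1}. After an affine map of determinant $1$ we may assume that $B_R\subset S\subset B_{nR}$. Then $\pp v(B_{R/2})\subset\bar B_{2h/R}$. If $c_n$ is small, the lower bound for $\mu_v(B_{R/2})$ gives
\begin{equation}\label{lower}
h^n\ge c\,l\,|S|^2 .
\end{equation}

\emph{Step 2}. Assume that $n\ge3$. In the original coordinates, define
\[
\xi(x):=\frac{\sup_{z\in S}e\cdot(z-x)}{W_e(S)},\qquad m(t):=\max\{-v(x):x\in\bar S,\ \xi(x)\le t\}.
\]
The function $m$ is concave on $[0,1]$, with $m(0)=0$ and $m(1)=h$. By convexity, $|S\cap\{\xi<t\}|\le nt|S|$.

Let $\ep/|S|\le t\le1$ and $\tilde v:=v+\xi\,m(t)/t$. Then $\tilde v\ge0$ on $\pp S$, and also on $\{\xi\ge t\}$ because $m$ is concave. So $\{\tilde v<0\}$ is a convex subset of $S\cap\{\xi<t\}$, on whose boundary $\tilde v$ vanishes. Also $\min\tilde v\le-m(t/2)+m(t)/2$. Hence \eqref{alexvol} implies that
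\[
m(t/2)-\tfrac12m(t)\le C(L|S|^2t^2)^{1/n}.
\]
Divide by $t/2$ and sum over $t=1,\frac12,\frac14,\dots$. Since $2/n<1$, the sum is dominated by its last term. Using also $m(1)\le C(L|S|^2)^{1/n}$, we obtain
\[
m(\delta)\le C(L|S|^2\delta^2)^{1/n}\qquad\mbox{for }\ep/|S|\le\delta\le1 .
\]
Take $\delta=\max\{\xi(a),\ep/|S|\}$. Then $m(\delta)\ge h/4$, and \eqref{lower} gives $\delta\ge c_1/\kappa$. If $c_n<c_1$, it follows that $\xi(a)\ge c_1/\kappa$, as claimed.

\emph{Step 3}. If $n=2$, consider $V(x,z):=v(x)+hz^2$ on $S':=\{V<0\}\subset S\times(-1,1)$. Since $\mu_V=2h\,\mu_v\otimes dz$, the function $V$ satisfies the two-sided bound with $2hl$, $2hL$ and $2\ep$ in place of $l$, $L$ and $\ep$. Moreover $|S'|\ge\frac23|S|$, and $S'$ projects onto $S$. The claim follows from Step 2, applied at $(a,0)$ in the direction $(e,0)$.
\end{proof}

We will apply the lemma both to $u$ and to its Legendre transform. To treat the two together, we say that a convex function $v$ is \emph{admissible} on a set if, for each $\tau\in(0,1]$, there are $0<l\le L\le\kappa(\tau)^2l$ such that
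\begin{equation}\label{adm}
l\big(|E|-\kappa(\tau)^2\tau\big)\le\mu_v(E)\le L\big(|E|+\kappa(\tau)^2\tau\big)
\end{equation}
for all its Borel subsets $E$. Clearly \eqref{Hset} implies admissibility.

Let $\kappa_k:=\kappa(2^{-(n+1)k})$, and call an integer $k\ge0$ \emph{good} if $\kappa_k\le2^{k/4}$. Suppose that $|S|\ge c_02^{-nk}$, and take $\tau=2^{-(n+1)k}$ in \eqref{adm}. Then the smallness condition on $\ep$ in Lemma \ref{lem:key} holds, with $\kappa=\kappa_k$, for all good $k\ge k_0(n,c_0)$. The integers that are not good contribute a bounded amount to $\sum1/\kappa_k$. Thus, by the monotonicity of $\kappa$,
\begin{equation}\label{goodsum}
\sum_{k_0\le k<m,\ k\text{ good}}\frac1{\kappa_k}\ \ge\ \frac{J(2^{-m})}{n+1}-k_0-C .
\end{equation}

\begin{proposition}\label{prop:exposed}
Assume \eqref{div}. Let $u$ be convex and admissible on an open convex set $\Omega$, and let $\ell\le u$ be affine. If $\Sigma:=\{x\in\Omega:u(x)=\ell(x)\}$ has more than one point, then it has no exposed point.
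\end{proposition}

\begin{proof}
Otherwise we may assume that $\ell=0$, that $0\in\Sigma$, and that $x_1<0$ on $\Sigma\setminus\{0\}$. Take a ball $B\Subset\Omega$ centered at $0$ whose boundary meets $\Sigma$, and choose $d>0$ such that $x_1<-d$ on $\Sigma\cap\pp B$. Define
\[
u_k:=u-2^{-k}(x_1+d),\qquad S_k:=\{u_k<0\},\qquad b_k:=\sup_{S_k}x_1\ge0 .
\]
The sets $S_k$ decrease. For large $k$ they lie in $B$, and $b_k\to0$. Each $S_k$ contains $\Sigma\cap\{x_1>-d\}$, so $W_{e_1}(S_k)\ge d$. Since $u$ is locally Lipschitz, $S_k$ also contains a ball of radius comparable to $2^{-k}$.

For large $k$ we have $\min u_k\ge-2^{-k}\cdot2d$. At a point $a\in\bar S_{k+1}$ with $a_1=b_{k+1}$ we have $u_k(a)\le-2^{-k-1}d$. Lemma \ref{lem:key} therefore gives $b_k-b_{k+1}\ge c_nd/\kappa_k$ for all large good $k$. By \eqref{goodsum} and \eqref{div}, this contradicts $b_k\ge0$.
\end{proof}

\begin{proposition}\label{prop:diam}
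Let $v$ be convex, let $\ell$ be a supporting affine function at $x_0$, and let $S_h:=\{v<\ell+h\}$. Suppose that $S_{h_0}$ is compactly contained in the domain of $v$, and that $v$ is admissible on $S_{h_0}$. Suppose also that $\diam S_{h_0}$ and the Lipschitz constant of $v-\ell$ on $S_{h_0}$ are at most $L_0$. Then
\[
\diam S_h\le C\omega(h)^c\qquad\mbox{for }0<h\le h_0,
\]
where $c=c(n)>0$ and $C=C(n,h_0,L_0)$.
\end{proposition}

\begin{proof}
Fix a unit vector $e$, and let $b_k$ be the supremum of $e\cdot(x-x_0)$ over $S_{2^{-k}}$. This set contains the ball of radius $2^{-k}/L_0$ about $x_0$, and its width in the direction $e$ is at least $b_k$. Apply Lemma \ref{lem:key} to $v-\ell-2^{-k}$, at a point of $\bar S_{2^{-k-1}}$ where $b_{k+1}$ is attained. We get $b_{k+1}\le(1-c_n/\kappa_k)b_k$ for all good $k\ge k_0(n,h_0,L_0)$. For the remaining $k$ we have $b_{k+1}\le b_k$. The conclusion follows from \eqref{goodsum} and \eqref{omega}.
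\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We write $\calS=\calS(\Omega,\lambda,\Lambda)$.

\emph{Step 1: strict convexity}. Let $\ell$ support $u\in\calS$ at a point of $\Omega$, and suppose that the compact convex set $\{x\in\bar\Omega:u=\ell\}$ has more than one point. It is the closed convex hull of its exposed points \cite[\S18]{Rockafellar}, and by Proposition \ref{prop:exposed} these all lie on $\pp\Omega$. So $u=\ell=0$ on the whole set. Then $u$ vanishes at an interior point, and hence identically. This is impossible, since $f>0$ a.e.

\emph{Step 2: compactness}. We claim that $\calS$ is compact in $C(\bar\Omega)$. It is equicontinuous by \eqref{alex} and \eqref{Hset}. The upper bound in \eqref{Hset} passes to the limit on open sets, and the lower bound on compact sets, so both hold for the limit on all Borel sets. Finally $\inf_\tau\tau\Lambda(\tau)=0$, since otherwise $\kappa(\tau)\ge c\tau^{-1/2}$ and \eqref{div} would fail. Thus the limit measure is absolutely continuous, proving the claim.

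Let $d=\frac12\dist(\Omega',\pp\Omega)$. By compactness and Step 1, there is $h_0>0$ such that for all $u\in\calS$, $x\in\Omega'$ and $z\in\bar\Omega$,
\begin{equation}\label{unif}
u(x)+u(z)-2u\Big(\frac{x+z}2\Big)<h_0\quad\Longrightarrow\quad|x-z|<d .
\end{equation}
The functions in $\calS$ are uniformly Lipschitz on the $d$-neighborhood of $\Omega'$.

\emph{Step 3: sections of $u$}. Fix $x\in\Omega'$ and $p\in\pp u(x)$. By \eqref{unif}, the set of $z$ with $u(z)<u(x)+p\cdot(z-x)+h_0$ lies in $B_d(x)$. Proposition \ref{prop:diam} now gives \eqref{mod2}, with $p$ in place of $\nabla u(x)$.

\emph{Step 4: sections of the Legendre transform}. Let $v(q):=\max_{z\in\bar\Omega}(q\cdot z-u(z))$. This function is Lipschitz on $\R^n$, and $\pp v(q)$ is the set of maximizers. The affine function $q\mapsto q\cdot x-u(x)$ supports $v$ at $p$, and the corresponding sections are
\[
S_h^*:=\{q:v(q)+u(x)-q\cdot x<h\}.
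\]
If $q\in S^*_{h_0}$ and $z\in\pp v(q)$, then $u(x)-u(z)-q\cdot(x-z)<h_0$. So $z\in B_d(x)$ by \eqref{unif}. Thus $S^*_{h_0}\subset\pp u(B_d(x))$, which is a uniformly bounded set.

Let $F\subset S^*_{h_0}$ be Borel and $E=\pp v(F)$. Then $F\subset\pp u(E)$. Every element of $\pp u(E)\setminus F$ is a subgradient at a point where $u$ is not differentiable, and these form a null set because $\mu_u$ is absolutely continuous. Hence $|F|=\mu_u(E)$, while $\mu_v(F)=|E|$. So \eqref{Hset} becomes
\[
\frac1{\Lambda(\tau)}\big(|F|-\Lambda(\tau)\tau\big)\le\mu_v(F)\le\frac1{\lambda(\tau)}\big(|F|+\lambda(\tau)\tau\big).
\]
Since $\lambda\le\Lambda\le\kappa^2$, we see that $v$ is admissible on $S^*_{h_0}$. Therefore $\diam S_h^*\le C\omega(h)^c$.

Every $S^*_h$ contains $\pp u(x)$, so $u$ is differentiable at $x$. If $y\in\Omega'$ and $y\ne x$, then $\nabla u(y)\in S_h^*$ for $h=C|x-y|$. With \eqref{omega}, this proves \eqref{mod1}.
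\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:entire}, assuming Theorem \ref{T2}]
Suppose that $u$ agrees with a supporting affine function at more than one point. By Proposition \ref{prop:exposed}, the contact set is a closed convex set without exposed points, so it contains a line \cite[\S18]{Rockafellar}. Then $\pp u(\R^n)$ lies in a hyperplane and $\mu_u=0$, a contradiction. Thus $u$ is strictly convex, its sections are bounded, and Theorems \ref{T1} and \ref{T2} apply on each of them.
\end{proof}

\section{Examples}

In this section we assume that \eqref{div} fails, and we prove Theorem \ref{T3}. The first step is to replace the bounds by slowly varying ones.

\begin{lemma}\label{lem:slow}
For every $\ep>0$ there are smooth functions $\lambda_*$ and $\Lambda_*$ on $(0,\infty)$, constant on $[1,\infty)$, that form a pair of bounds for which \eqref{div} fails, and such that $\lambda\le\lambda_*$, $\Lambda_*\le\Lambda$ on $(0,1]$ and
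\[
|(t\pp_t)^i\log\lambda_*|+|(t\pp_t)^i\log\Lambda_*|\le\ep\qquad\mbox{for }i=1,2 .
\]
\end{lemma}

\begin{proof}
Let $\alpha(k)=\log\Lambda(e^{-k})$ and $\beta(k)=-\log\lambda(e^{-k})$, extended as constants for $k\le0$. For small $\delta>0$ set $\alpha_1(k):=\inf_{j\ge0}(\alpha(k-j)+\delta j)$, and define $\beta_1$ in the same way. These functions are nonnegative, nondecreasing and $\delta$-Lipschitz, with $\alpha_1\le\alpha$ and $\beta_1\le\beta$. By monotonicity,
\[
(\alpha_1+\beta_1)(k)\ge\inf_{j\ge0}\big((\alpha+\beta)(k-j)+\delta j\big).
\]
Hence
\[
e^{-(\alpha_1+\beta_1)(k)/2}\le\sum_{j=0}^\infty e^{-\delta j/2}\,e^{-(\alpha+\beta)(k-j-1)/2}.
\]
The right side is integrable over $k\ge0$, because $e^{-(\alpha+\beta)/2}$ is. Finally, average $\alpha_1$ and $\beta_1$ over $[k-1,k]$ against a fixed smooth kernel. This lowers each of them by at most $\delta$, and makes their first two derivatives $O(\delta)$.
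\end{proof}

We fix a small absolute constant $\ep$, replace $\lambda,\Lambda$ by $\lambda_*,\Lambda_*$, and drop the stars. Constants may now depend on $n,\lambda,\Lambda$. It is enough to construct solutions such that, for every $t\in(0,1]$,
\begin{equation}\label{pointwise}
c\lambda(t)\le f\le C\Lambda(t)\qquad\mbox{outside a set of measure at most }Ct .
\end{equation}
Indeed, \eqref{pointwise} and slow variation give $\int(1-f/(c\lambda(t)))_+\le Ct$ and
\[
\int(f-C\Lambda(t))_+\le C'\sum_{j\ge0}2^{-j}t\,\Lambda(2^{-j-1}t)\le C''t\Lambda(t).
\]
Taking $t=\tau/C$ in the first inequality and $t=\tau$ in the second, we obtain \eqref{H} for the pair $\lambda/C,C\Lambda$, with a larger $C$.

\begin{proof}[Proof of Theorem \ref{T3}(a)]
\emph{Step 1: splitting}. Let $G$ be a finite union of open cubes on which a function has constant Hessian $A$. Suppose that $A=\theta A_++(1-\theta)A_-$, where $0<\theta<1$ and $A_+-A_-$ is a multiple of $e_i\otimes e_i$. We recall the usual way to perturb the function. Add $N^{-2}\psi(x)\Phi(Nx_i)$, where $N$ is large and $\psi\in C_c^\infty(G;[0,1])$ equals $1$ on most of $G$. Here $\Phi$ is smooth and periodic, and $A+\Phi''e_i\otimes e_i$ lies in the segment $[A_-,A_+]$ and equals one of its endpoints on most of a period.

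The perturbation is as small as we like in $C^1$, and the new Hessian is as close as we like to $[A_-,A_+]$. It equals $A_+$ on an open set whose measure is as close as we like to $\theta|G|$. At an arbitrarily small cost in measure, we may take this set to be a finite union of arbitrarily small cubes with disjoint closures contained in $G$.

\emph{Step 2: iteration}. In this proof a subscript $j$ on $\lambda,\Lambda,\kappa$ denotes the value at $2^{-j}$. Since \eqref{div} fails, $\sum1/\kappa_j<\infty$. Choose $j_0$ with $\kappa_{j_0}\ge2$, and let
\[
b_j:=2^{-j}\sqrt{\lambda_j\Lambda_j},\qquad A_j:=\diag(2^j,b_j,1,\dots,1).
\]
By slow variation, $b_{j+1}<b_j$. We start with $u_{j_0}(x)=\frac12x\cdot A_{j_0}x$ and a unit cube $G_{j_0}$.

Suppose that $D^2u_j=A_j$ on $G_j$. First split the entry $2^j$ into $2^{j+1}$ and $2^j/\kappa_j$. The first value has weight greater than $\frac12(1-1/\kappa_j)$. Where this value is taken, split the entry $b_j$ into $b_{j+1}$ and $\kappa_jb_j$. Here the first value has weight greater than $1-1/\kappa_j$. Along both segments the matrices are positive definite, with determinant in $[\lambda_{j+1},2\Lambda_j]$.

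We obtain a smooth convex function $u_{j+1}$ such that $u_{j+1}-u_j\in C_c^\infty(G_j)$, $\|u_{j+1}-u_j\|_{C^1}\le2^{-j}$, and
\[
\tfrac12\lambda_{j+1}\le\det D^2u_{j+1}\le4\Lambda_j\qquad\mbox{in }G_j .
\]
Moreover $D^2u_{j+1}=A_{j+1}$ on a set $G_{j+1}\Subset G_j$, a finite union of cubes of diameter at most $2^{-j}$ with disjoint closures, and
\[
\tfrac12(1-1/\kappa_j)^2|G_j|\le|G_{j+1}|\le\tfrac12|G_j| .
\]
The upper bound holds because $\pp_{11}u_{j+1}$ is nonnegative and has mean $2^j$ on $G_j$. Since $\sum1/\kappa_j<\infty$, it follows that $c\le2^j|G_j|\le C$.

\emph{Step 3: the limit}. The functions $u_j$ converge in $C^1$ to a convex function $u$ that equals $u_j$ outside $G_j$. The set $Z:=\bigcap\bar G_j$ is null and contains no segment. Away from $Z$, the function $u$ is smooth with $D^2u>0$, so $u$ is strictly convex. Since $u-u_j$ is supported in $\bar G_j$,
\[
\mu_u(\bar G_j)=\mu_{u_j}(\bar G_j)=\sqrt{\lambda_j\Lambda_j}\,|G_j|\to0,\qquad
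(\pp_{11}u)(\bar G_j)=2^j|G_j|\ge c .
\]
Thus $\mu_u$ is absolutely continuous and its density satisfies \eqref{pointwise}, whereas the measure $\pp_{11}u$ charges $Z$. It remains to subtract a large constant from $u$ and to take for $\Omega$ the ellipsoid on which the result is negative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(b) and (c)]
We write $x=(y,z)\in\R^{n-1}\times\R$, and $\approx$ denotes comparability of positive numbers or of quadratic forms.

\emph{Step 1}. Since \eqref{div} fails, we can define an even function $\chi\ge0$ by
\[
\chi(z)=0\quad\mbox{for }|z|\le1,\qquad\int_0^{\chi(z)}\frac{dt}{t\kappa(t)}=|z|-1\quad\mbox{for }|z|>1 .
\]
For $|z|>1$ we have $|\chi'|=\chi\kappa(\chi)$ and $0\le\chi''\le\chi\kappa(\chi)^2$. By slow variation, $t\kappa(t)$ is increasing and $t\kappa(t)^2\to0$ as $t\to0$. So $\chi$ is convex and $C^2$. Define
\[
R:=\sqrt{|y|^2+\chi(z)^2},\qquad\Theta(t):=t^{2-2/n}\lambda(t)^{1/n},\qquad V:=\Theta(R).
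\]
Since $n\ge3$ and $\ep$ is small, $t^2\Theta''\approx t\Theta'\approx\Theta$. The Hessian of $\Theta(|\cdot|)$ on $\R^n$ is therefore comparable to $\Theta|\cdot|^{-2}I$. By the chain rule, on $\{R>0\}$,
\[
D^2V\approx\frac V{R^2}\diag(1,\dots,1,\chi'^2+\chi\chi''),\qquad\nabla V\otimes\nabla V\le CV\,D^2V .
\]
Let $u:=(1+\delta z^2)V$ on the slab $\{|z|<2\}$. For $\zeta\in\R^n$,
\[
\zeta\cdot D^2u\,\zeta=(1+\delta z^2)\,\zeta\cdot D^2V\zeta+4\delta z\,\zeta_n\nabla V\cdot\zeta+2\delta V\zeta_n^2 .
\]
The middle term is at most $\delta V\zeta_n^2+C\delta\,\zeta\cdot D^2V\zeta$ in absolute value. So for a small fixed $\delta>0$ we have $D^2u\approx D^2V+Ve_n\otimes e_n$, and hence
\[
\det D^2u\approx\lambda(R)\Big(1+\frac{\chi'^2+\chi\chi''}{R^2}\Big).
\]
Since $\chi'^2+\chi\chi''\le2\chi^2\kappa(\chi)^2\le2R^2\kappa(R)^2$, we conclude that
\begin{equation}\label{detR}
c\lambda(R)\le\det D^2u\le C\Lambda(R)\qquad\mbox{on }\{R>0\}.
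\end{equation}

\emph{Step 2}. The function $u$ is convex and $C^1$ on the slab, and both $u$ and $\nabla u$ vanish on the segment $\{R=0\}$. So $\mu_u$ does not charge this segment. For small $h>0$, the set $\Omega=\{u<h\}$ is compactly contained in the slab, and $|\Omega\cap\{R<t\}|\le Ct^{n-1}$. Thus \eqref{detR} gives \eqref{pointwise}, and $u-h$ proves (b).

\emph{Step 3}. Carry out the same construction for the pair $1/\Lambda,1/\lambda$, which has the same function $\kappa$, and let $v(p)=\max_{\bar\Omega}(p\cdot x-u)$. Then $\pp v(0)$ is the segment $\{R=0\}$. So $v$ is not differentiable at $0$, and $\mu_v(\{0\})=0$. For small $p\ne0$ there is a unique $x$ with $\nabla u(x)=p$, and
\[
c\lambda(R(x))\le\det D^2v(p)=\frac1{\det D^2u(x)}\le C\Lambda(R(x)).
\]
The points $p$ for which $R(x)<t$ have measure at most
\[
\mu_u(\{R<t\})\le C\sum_{j\ge0}\frac{(2^{-j}t)^{n-1}}{\lambda(2^{-j}t)}\le Ct .
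\]
So \eqref{pointwise} holds near $0$. Finally, $v(0)=0$ and $v>0$ elsewhere, since $u$ is differentiable at its minimum. Thus $v-h'$, on the set $\{v<h'\}$ with $h'$ small, proves (c).
\end{proof}

\section{Proof of Theorem \ref{T2}}

The main work is in Propositions \ref{prop:CZ} and \ref{prop:tail}, which concern smooth solutions. We write $x=(x_1,y)\in\R\times\R^{n-1}$ and $Q_\rho:=(-\rho,\rho)\times B^{n-1}_\rho$. We begin by stating a lemma about an obstacle problem in the $y$ variables, whose proof is postponed to the end of the section.

Fix numbers $0<r<R<\rho<2R$ and $\beta,\Pi>0$, and set
\begin{equation}\label{eps}
B:=B^{n-1}_\rho,\qquad B':=B^{n-1}_{3R},\qquad\ep:=\tfrac92R^2\beta^{1/(n-1)} .
\end{equation}
Let $\calC$ be the set of convex functions $g\in C^{1,1}(\bar B')$ such that $|\nabla g|\le\Pi$ and
\begin{equation}\label{mid}
g(y)+g(y')-2g\Big(\frac{y+y'}2\Big)>\ep\qquad\mbox{whenever }|y-y'|>r .
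\end{equation}
This set is convex. For $g\in\calC$ and $0\le b\le\beta$ we define
\[
P_bg:=\sup\{\gamma\in C(\bar B'):\gamma\mbox{ convex},\ \gamma\le g,\ \det D^2\gamma\ge b\mbox{ a.e. in }B\}
\]
and
\[
\calD(g):=\int_0^\beta\int_B(g-P_bg)\,dy\,db,\qquad N(g):=\{P_\beta g<g\}.
\]
Note that $P_b$ is monotone and commutes with the addition of constants. So it is $1$-Lipschitz for the uniform norm, and $\calD(g+\mathrm{const})=\calD(g)$.

\begin{lemma}\label{lem:obstacle}
Let $g,g'\in\calC$, $\gamma=P_\beta g$, $N=N(g)$ and $Y=\det D^2g$.
\begin{enumerate}
\item[(i)] The function $\gamma$ is convex, $g-\ep\le\gamma\le g$, and $N\subset\bar B^{n-1}_{\rho+r}$.
\item[(ii)] We have $\mu_\gamma=\beta\mathbf1_B\,dy$ on $N$. On $B'\setminus N$ we have $\pp\gamma=\{\nabla g\}$, and $Y\ge\beta\mathbf1_B$ a.e.
\item[(iii)] $\displaystyle\calD(g')\ge\calD(g)+\int_N(g'-g)(\beta\mathbf1_B-Y)\,dy$.
\end{enumerate}
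\end{lemma}

The following decomposition involves no assumption on the size of $f$.

\begin{proposition}\label{prop:CZ}
Let $u$ be smooth, with $D^2u>0$, near $\bar Q_{3R}$. Write $f=\det D^2u$ and $w=u_{11}$. With $r,\rho,\beta,\ep$ as above, assume that for $x,x'\in\bar Q_{3R}$,
\begin{equation}\label{midu}
u(x)+u(x')-2u\Big(\frac{x+x'}2\Big)\le\ep\quad\Longrightarrow\quad|x-x'|\le r .
\end{equation}
Then there is a measurable set $N\subset Q_\rho$ such that $\beta w\le f$ a.e. in $Q_\rho\setminus N$, and
\begin{align}
\int_N\frac fw\,dx&\le\beta|N|,\label{CZ1}\\
\int_N\Big(w-\frac f\beta\Big)dx&\le\int_{Q_\rho\setminus Q_{\rho-r}}w\,dx.\label{CZ2}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: the partial Legendre transform}. For $s\in\R$ and $y\in\bar B'$, define
\[
g_s(y):=\min_{|x_1|\le\rho}\big(u(x_1,y)-sx_1\big),
\]
and let $\xi(s,y)$ be the minimizer. Then $\xi$ is Lipschitz, $\pp_sg_s=-\xi$, and $\nabla g_s(y)=\nabla_yu(\xi,y)$. Each $g_s$ is convex, and \eqref{midu} implies \eqref{mid}. So $g_s\in\calC$, where $\Pi=\max_{\bar Q_{3R}}|\nabla u|$. We write
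\[
X:=-\pp_s^2g_s\ge0,\qquad Y:=\det D_y^2g_s .
\]
Let $G:=\{(s,y):y\in B,\ |\xi(s,y)|<\rho\}$. The map $x\mapsto(u_1(x),y)$ is a diffeomorphism from $Q_\rho$ onto $G$, with inverse $(s,y)\mapsto(\xi,y)$. On $G$, the matrix $D^2_yg_s$ is the Schur complement of $u_{11}$ in $D^2u$. Thus, under this change of variables,
\begin{equation}\label{change}
X=\frac1w,\qquad Y=\frac fw,\qquad ds\,dy=w\,dx .
\end{equation}
For $y\in B$ and $(s,y)\notin G$ we have $X=0$ a.e.

The set $\mathcal N:=\{(s,y):y\in N(g_s)\}$ is open. We let $N\subset Q_\rho$ be the set that corresponds to $\mathcal N\cap G$. Lemma \ref{lem:obstacle}(ii) shows that $\beta w\le f$ a.e. in $Q_\rho\setminus N$.

\emph{Step 2: proof of \eqref{CZ1}}. Let $\delta_h^2$ denote the centered second difference in $s$ with step $h$. Applying Lemma \ref{lem:obstacle}(iii) with $g=g_s$ and $g'=g_{s\pm h}$, and adding, we get
\[
\delta^2_h\calD(g_s)\ge\int_{N(g_s)}(\delta_h^2g_s)(\beta\mathbf1_B-Y)\,dy .
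\]
For $\pm s>\Pi$ we have $g_s(y)=u(\pm\rho,y)\mp s\rho$. So $s\mapsto\calD(g_s)$ is constant near $+\infty$ and near $-\infty$, and the left side has integral zero over $s\in\R$. The functions $h^{-2}\delta_h^2g_s$ are uniformly bounded, vanish for $|s|>\Pi+h$, and converge to $-X$ a.e. Therefore
\[
\iint_{\mathcal N}X\,(Y-\beta\mathbf1_B)\,ds\,dy\le0 .
\]
The integrand is nonnegative for $y\notin B$, and it vanishes a.e. on the rest of $\mathcal N\setminus G$. So the integral over $\mathcal N\cap G$ is nonpositive. By \eqref{change}, this is \eqref{CZ1}.

\emph{Step 3: proof of \eqref{CZ2}}. Fix $s$, write $g=g_s$ and $\gamma=P_\beta g$, and let
\[
E:=\{y\in N(g):(\xi(s,y),y)\in Q_\rho\},\qquad E^-:=\{y\in N(g):(\xi(s,y),y)\in Q_{\rho-r}\}.
\]
We claim that $\pp\gamma(E^-)\subset\nabla g(E)$, up to a null set.

Let $y\in E^-$, $p\in\pp\gamma(y)$ and $x=(\xi(s,y),y)$. Since $g-\ep\le\gamma\le g$, the function $z\mapsto u(z)-(s,p)\cdot z$ exceeds its minimum over $[-\rho,\rho]\times\bar B'$ by at most $\ep$ at $x$. Let $x'=(x_1',y')$ be the minimum point. Then \eqref{midu} gives $|x-x'|\le r$, so $x'\in Q_\rho$. Moreover $x_1'=\xi(s,y')$ and $\nabla g(y')=p$. If $y'\notin N(g)$, then $y'\ne y$ and $p\in\pp\gamma(y')$, and this happens only for a null set of $p$. Otherwise $y'\in E$. This proves the claim.

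It follows that $\beta|E^-|=\mu_\gamma(E^-)\le\int_EY\,dy$. Integrating in $s$ and using \eqref{change}, we find that $\beta\int_{N\cap Q_{\rho-r}}w\le\int_Nf$, which implies \eqref{CZ2}.
\end{proof}

\begin{proposition}\label{prop:tail}
Assume \eqref{div}. Let $u\in\calS(\Omega,\lambda,\Lambda)$ be smooth in $\Omega$, with $D^2u>0$, and let $\bar Q_{3R}\subset\Omega$. Then
\[
\int_{Q_R\cap\{u_{11}>T\}}u_{11}\,dx\le C\omega(1/T)^c\qquad\mbox{for all }T>0,
\]
where $c=c(n)>0$ and $C$ depends only on $\Omega,R,\lambda,\Lambda$.
\end{proposition}

\begin{proof}
We write $w=u_{11}$ and define
\[
\zeta:=\frac1R\int_R^{2R}\mathbf1_{Q_\rho}\,d\rho,\qquad M(T):=\int_{\{w>T\}}\zeta w\,dx .
\]
Thus $0\le\zeta\le1$, and $\zeta=1$ on $Q_R$. Integration in $x_1$ gives $M(T)\le\int_{Q_{2R}}w\le C$.

\emph{Step 1: an inequality at one level}. Let $A>1$ and $0<\beta\le1/A$. The left side of \eqref{midu} is the sum of the heights of $u(x)$ and $u(x')$ above the tangent plane at the midpoint. So by \eqref{mod2} and \eqref{omega}, condition \eqref{midu} holds with $r=C\omega(1/A)^c$. We assume from now on that $A\ge A_0$, where $A_0$ is so large that $r<R$.

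For $T>0$ define
\begin{equation}\label{Hdef}
H:=\frac{(w-T)(w-f/\beta)}w\ \mathbf1_{\{w>\min(T,\,f/\beta)\}} .
\end{equation}
Let $N$ be the set given by Proposition \ref{prop:CZ}. Outside $N$ we have $w\le f/\beta$ a.e., so $H\le0$. Removing the indicator function can only increase $H$. Hence
\[
\int_{Q_\rho}H\le\int_N\Big(w-\frac f\beta\Big)-\frac T\beta\int_N\Big(\beta-\frac fw\Big)\le\int_{Q_\rho\setminus Q_{\rho-r}}w .
\]
Averaging over $\rho\in(R,2R)$, we obtain
\begin{equation}\label{onelevel}
\int\zeta H\,dx\le\frac rR\int_{Q_{2R}}w\le C\omega(1/A)^c .
\end{equation}

\emph{Step 2: integration over a range of levels}. Let $A'>A$ and $\tau\le(A')^{-2}$. Set $K:=2\kappa(\tau)$ and $\ell:=\log(A'/A)$, and assume that $\ell\ge4\log K+4$. We claim that
\begin{equation}\label{block}
\frac\ell2M(A')\le K\big(M(A)-M(A')\big)+C\ell\,\omega(1/A)^c .
\end{equation}

Let $\bar f:=\sqrt{\lambda(\tau)\Lambda(\tau)}$ and $a:=f/\bar f$. For $T$ in the interval $I:=[KA,A'/K]$ we take $\beta=\bar f/T$. Then $\beta\le\lambda(\tau)/A\le1/A$, so \eqref{onelevel} applies to
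\[
H_T=w\Big(1-\frac Tw\Big)\Big(1-\frac{aT}w\Big)\mathbf1_{\{T<z\}},\qquad z:=\frac w{\min(1,a)} .
\]
Put $\bar H:=\int_IH_T\,dT/T$ and $\ell_0:=\int_IdT/T=\ell-2\log K$. We will use the fact that $H_T\ge w-(1+a)T$ when $T<z$.

First consider a point at which $1/K\le a\le K$. There are three cases.
\begin{itemize}
\item If $w\le A$, then $z\le T$ for all $T\in I$, so $\bar H=0$.
\item If $w>A'$, then $H_T\ge w-2KT$ on $I$, so $\bar H\ge\ell_0w-2A'\ge(\ell_0-2)w$.
\item If $A<w\le A'$, we note that for $T<z$,
\[
H_T\ge w\Big(1-\frac Tz\Big)\Big(1-\frac{KT}z\Big)\ge-\frac{KwT}z ,
\]
so that $\bar H\ge-Kw$.
\end{itemize}
Next let $Z$ be the set where $a\notin[1/K,K]$, that is, where $f<\lambda(\tau)/2$ or $f>2\Lambda(\tau)$. On $Z$ we simply use $H_T\ge w\mathbf1_{\{w>A'\}}-(1+a)T$, which gives
\[
\bar H\ge\ell_0w\mathbf1_{\{w>A'\}}-(1+a)A'/K .
\]
By \eqref{H} we have $|Z|\le3\tau$, and then $\int_Zf\le4\Lambda(\tau)\tau$ by \eqref{Hset}. Thus $\int_Z(1+a)\le4K\tau$.

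Combining these bounds with \eqref{onelevel}, we arrive at
\[
(\ell_0-2)M(A')-K\big(M(A)-M(A')\big)-4A'\tau\le C\ell_0\,\omega(1/A)^c .
\]
Here $\ell_0-2\ge\ell/2$ and $A'\tau\le1/A\le\omega(1/A)$. We may assume that $c\le1$, and \eqref{block} follows.

\emph{Step 3: iteration}. Define
\[
T_j:=\exp(2^j),\qquad K_j:=2\kappa(1/T_{j+2}),\qquad J_j:=J(1/T_j).
\]
Fix $i$ with $T_i\ge A_0$, and let $E_i:=2Ce^{-cJ_i}$, with $C$ and $c$ as in \eqref{block}. For $A\ge T_i$, inequality \eqref{block} implies that
\begin{equation}\label{contract}
(M(A')-E_i)_+\le\Big(1+\frac\ell{2K}\Big)^{-1}(M(A)-E_i)_+ .
\end{equation}

Let $j\ge i$, and suppose first that $4\log K_j+4\le2^j$. Divide $[\log T_j,\log T_{j+1}]$ into equal intervals whose length $\ell$ lies between $4\log K_j+4$ and $8\log K_j+8$. On each of them we apply \eqref{contract} with $\tau=1/T_{j+2}$. Since $\ell/(2K_j)\le4$, and $\log(1+x)\ge x/3$ on $[0,4]$, we get
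\[
(M(T_{j+1})-E_i)_+\le\exp\Big(-\frac{2^j}{6K_j}\Big)(M(T_j)-E_i)_+ .
\]
For the other values of $j$ we use only $M(T_{j+1})\le M(T_j)$. For these values $K_j>\exp(2^{j-2}-1)$, so the sum of $2^j/K_j$ over all of them is bounded by an absolute constant. Also $J_{j+3}-J_{j+2}\le8\cdot2^j/K_j$ for every $j$, by the monotonicity of $\kappa$. It follows that
\[
M(T_j)\le E_i+C\exp\Big(-\frac{J_{j+2}-J_{i+2}}{48}\Big)\qquad\mbox{for }j\ge i .
\]
By \eqref{omega} we have $J_{k+1}\le2J_k$, and by \eqref{div} we have $J_k\to\infty$. For large $j$, choose $i$ to be the largest index with $J_{i+2}\le J_j/2$. Then $J_i\ge J_{i+3}/8>J_j/16$, and so $M(T_j)\le Ce^{-cJ_j}$ with a smaller $c=c(n)$. Since $J(1/T)\le2J_j$ for $T_j\le T\le T_{j+1}$, and since $M$ is bounded and nonincreasing, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Extend $f$ by $1$ outside $\Omega$, and mollify it to get smooth positive functions $f_k$. Since $\lambda\le1\le\Lambda$, Jensen's inequality shows that $f_k$ satisfies \eqref{H} with the same pair of bounds. Let $u_k\in\calS(\Omega,\lambda,\Lambda)$ solve $\det D^2u_k=f_k$. By \cite{CY}, $u_k$ is smooth in $\Omega$, with $D^2u_k>0$. By the compactness of $\calS(\Omega,\lambda,\Lambda)$ and uniqueness, $u_k\to u$ uniformly.

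We may take $\Omega'$ to be open. Cover $\bar\Omega'$ by finitely many small cylinders, and apply Proposition \ref{prop:tail} in each coordinate direction. Since $|D^2u_k|\le\Delta u_k$, we find that
\[
\int_{\Omega'}(|D^2u_k|-T)_+\le C\omega(1/T)^c .
\]
The right side tends to $0$ as $T\to\infty$, so the Hessians are uniformly integrable on $\Omega'$. Hence $u\in W^{2,1}(\Omega')$, and $D^2u_k\rightharpoonup D^2u$ in $L^1(\Omega')$. The inequality passes to the limit by convexity. It implies \eqref{tail}, because $|D^2u|\le2(|D^2u|-T/2)_+$ where $|D^2u|>T$.
\end{proof}

It remains to prove the lemma on the obstacle problem. Parts (i) and (ii) follow from Perron's method. The point of (iii) is that $\calD$ is convex for an elementary reason, while its derivative can be computed from a second, variational formula.

\begin{proof}[Proof of Lemma \ref{lem:obstacle}]
We write $\nu:=\mathbf1_B\,dy$. A convex function $\gamma$ satisfies $\det D^2\gamma\ge b$ a.e. in $B$ if and only if $\mu_\gamma\ge b\nu$.

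\emph{Step 1: proof of (i) and (ii)}. We prove these for every $b\in[0,\beta]$. The function
\[
\gamma_0:=g+\tfrac12b^{1/(n-1)}(|y|^2-9R^2)
\]
is a competitor in the definition of $\gamma:=P_bg$, so $g-\ep\le\gamma\le g$. Let $\ell$ be the tangent plane of $g$ at a point $y_0$ with $|y_0|>\rho+r$. By \eqref{mid} we have $\ell<g-\ep\le\gamma_0$ on $B$. So $\max(\gamma_0,\ell)$ is a competitor, and $\gamma(y_0)=g(y_0)$. This proves (i).

The maximum of two competitors is a competitor. Thus $\gamma$ is a locally uniform limit of competitors, and $\mu_\gamma\ge b\nu$. Let $V$ be a ball in $\{\gamma<g\}$ so small that $\max_{\bar V}\gamma<\min_{\bar V}g$. Solve $\mu_{\tilde\gamma}=b\nu$ in $V$ with $\tilde\gamma=\gamma$ on $\pp V$. Then $\gamma\le\tilde\gamma<g$ in $V$, and the extension of $\tilde\gamma$ by $\gamma$ is convex and is a competitor. So $\tilde\gamma=\gamma$, and $\mu_\gamma=b\nu$ on $\{\gamma<g\}$.

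At a point of $B'$ where $\gamma=g$, we have $\emptyset\ne\pp\gamma\subset\pp g=\{\nabla g\}$. Therefore $Y\,dy=\mu_\gamma\ge b\nu$ on the contact set. This proves (ii). It also shows, for $b=\beta$, that
\begin{equation}\label{sigma}
\sigma_g:=\mu_{P_\beta g}-\mu_g=(\beta\mathbf1_B-Y)\mathbf1_{N}\,dy .
\end{equation}

\emph{Step 2: $\calD$ is convex}. By Minkowski's determinant inequality, a convex combination of competitors for $g$ and $g'$ is a competitor for the same combination of $g$ and $g'$. So $P_bg(y)$ is a concave function of $g$, and $\calD$ is convex on $\calC$.

\emph{Step 3: a variational formula for $\calD$}. For $\gamma\in C(\bar B')$ let
\[
\gamma^*(p):=\max_{y\in\bar B'}(p\cdot y-\gamma(y)),\qquad\calE_b(\gamma):=\int_{|p|<\Pi}\gamma^*(p)\,dp+b\int\gamma\,d\nu .
\]
For a.e. $p$ the maximizer is unique and equals $\nabla\gamma^*(p)$. Let $\hat\mu_\gamma$ be the image of Lebesgue measure on $\{|p|<\Pi\}$ under this map. Testing the definition of $(\gamma')^*$ at $\nabla\gamma^*(p)$ gives
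\begin{equation}\label{subgrad}
\calE_b(\gamma')-\calE_b(\gamma)\ge\int(\gamma-\gamma')\,d(\hat\mu_\gamma-b\nu)\qquad\mbox{for all }\gamma'\in C(\bar B').
\end{equation}
Uniqueness of the maximizer and dominated convergence give, for continuous $\psi$,
\begin{equation}\label{deriv}
\frac d{dt}\Big|_{t=0}\calE_b(\gamma+t\psi)=-\int\psi\,d(\hat\mu_\gamma-b\nu).
\end{equation}
If $\gamma$ is convex and $\Pi$-Lipschitz, then $\hat\mu_\gamma=\mu_\gamma$ in $B'$, and the restriction of $\hat\mu_\gamma$ to $\pp B'$ depends only on the values of $\gamma$ near $\pp B'$. This applies to $g$, and also to $P_bg$, which is convex and agrees with $g$ near $\pp B'$. In particular $\hat\mu_{P_\beta g}-\hat\mu_g=\sigma_g$.

By Step 1, the measure $\hat\mu_{P_bg}-b\nu$ is nonnegative and is carried by $\{P_bg=g\}$. So \eqref{subgrad} implies that
\begin{equation}\label{minim}
\calE_b(\gamma')-\calE_b(P_bg)\ge\int(g-g')\,d(\hat\mu_{P_bg}-b\nu)\qquad\mbox{whenever }\gamma'\le g' .
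\end{equation}
Taking $g'=g$, we see that $P_bg$ minimizes $\calE_b$ among the functions below $g$. Hence
\[
b\mapsto\calE_b(g)-\calE_b(P_bg)=\max_{\gamma\le g}\big(\calE_b(g)-\calE_b(\gamma)\big)
\]
is a maximum of affine functions of $b$. It has the bounded subgradient $\int(g-P_bg)\,d\nu$ at each $b\in[0,\beta]$, and it vanishes at $b=0$ because $P_0g=g$. Integrating in $b$, we conclude that
\begin{equation}\label{Dvar}
\calD(g)=\calE_\beta(g)-\calE_\beta(P_\beta g).
\end{equation}

\emph{Step 4: proof of (iii)}. Let $\psi=g'-g$ and $g_t=g+t\psi$, and fix $t\in(0,1)$. We use \eqref{Dvar}. Expand its first term by \eqref{deriv}, and bound its second term by \eqref{minim}, applied with $g_t$, $g_{t+\delta}$ and $P_\beta g_{t+\delta}$ in place of $g$, $g'$ and $\gamma'$. For small $\delta$ of either sign, this gives
\[
\calD(g_{t+\delta})-\calD(g_t)\le\delta\int\psi\,d\sigma_{g_t}+o(\delta).
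\]
Since $t\mapsto\calD(g_t)$ is convex, it is therefore differentiable, with derivative $\int\psi\,d\sigma_{g_t}$. As $t\to0$ we have $P_\beta g_t\to P_\beta g$ uniformly. The measures $\sigma_{g_t}$ are supported in a fixed compact subset of $B'$, so they converge weakly to $\sigma_g$. By convexity, $\calD(g')-\calD(g)\ge\int\psi\,d\sigma_g$. In view of \eqref{sigma}, this is (iii).
\end{proof}

\end{document}
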